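# Diffusivity of the random wind-tree model in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Ehrenfest wind-tree model, a point particle bounces among axis-parallel cubes centred at the points of a Poisson process. Convergence of its trajectory to Brownian motion has been known only when the density of cubes tends to zero as time grows. We prove it at every small fixed density, in all sufficiently high dimensions. The main obstacle is that the particle can be sent back along its own path for a very long time. We control these retracings by Hardy's inequality on the cross-section of a beam of trajectories.

## 1. Introduction and main result

### 1.1. Transport without chaos

The wind-tree model of P. and T. Ehrenfest [EE] is one of the oldest mechanical models of diffusion. Its obstacles have flat facets, so nearby trajectories do not separate exponentially. This makes it a standard test of whether diffusion requires microscopic chaos [DCB].

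Its long-time behaviour is delicate. Among periodic obstacles in the plane, the particle typically travels a distance $t^{2/3+o(1)}$ [DHL]. For Poisson obstacles in the plane, Hauge and Cohen [HC] found that overlapping squares make the particle retrace long stretches of its path. They predicted that the diffusion coefficient then vanishes; see also [BH].

The known scaling limits concern vanishing density. Gallavotti [G] derived the linear Boltzmann equation, and Lutsko and Marklof [LM] recently treated the periodic counterpart. Lutsko and Tóth [LT] proved an invariance principle in a joint limit of long time and low density. They single out the invariance principle at fixed density as a fundamental open problem. We solve it in high dimensions.

### 1.2. Diffusivity of the wind-tree process

Let $\omega$ be a Poisson process on $\mathbb R^d$ with intensity $r^{1-d}$. The *trees* are the cubes $y+[-r/2,r/2]^d$, $y\in\omega$. They may overlap, and they cover a fraction $1-e^{-r}$ of space. Fix $p_1,\dots,p_d>0$ with $\sum p_i=1$, and let $\mathcal V=\{(\pm p_1,\dots,\pm p_d)\}$.

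Condition on the origin being uncovered. Let $X_t$ be the billiard trajectory started there with a velocity $u\in\mathcal V$. We write $\mathbb P_u$ for the joint law of $\omega$ and $X$, and $\mathbb P$ when $u$ is uniform.

**Theorem 1.1.** *Let $d\ge2000$. For every sufficiently small $r>0$ there are numbers $\sigma_1,\dots,\sigma_d\in(0,\infty)$ and an event $\mathcal E$ such that the following holds as $T\to\infty$ with $r$ fixed.*

1. *Conditionally on $\mathcal E$, the trajectory is transient, and $(T^{-1/2}X_{Tt})_{t\ge0}$ converges in law, for locally uniform convergence, to Brownian motion with covariance $\operatorname{diag}(\sigma_1^2,\dots,\sigma_d^2)$.*
2. *On $\mathcal E^c$, the rescaled trajectory converges to zero in probability.*

*Moreover, $\mathbb P(\mathcal E)\to1$ as $r\to0$.*

An exceptional event is unavoidable, since trees can enclose the origin. The theorem of [LT], in the same units, requires $r\to0$ and $T=o(r^{-2})$. We have not optimized the number $2000$. Our method needs cut times, so it cannot reach $d\le4$, and the three-dimensional problem remains open.

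The closest works in method are those of Elboim and Sly [ES] on the interchange process, Elboim, Gloria and Hernández [EGH] on the mirror walk, and Elboim and Kozma [EK] on once-reinforced random walk; see also [CT]. From [ES, EGH, EK] we use the induction on time scales, the notions of sparse past and relaxed time, and the comparison with a concatenation of independent paths.

Two difficulties are specific to the present model. First, finitely many trees can detain the particle for an arbitrarily long time, and we know no rate for the tail of this time. Second, a tube of length $n$ can be traversed again while revealing almost nothing new.

### 1.3. Ideas in the proof

The induction has one hypothesis: the past and the future of a typical time explore disjoint regions. Such *cut times* factorize the law of the path. This gives anticoncentration, so that a new path avoids any set that is sparse around its starting point. We must show that few cut times are destroyed later.

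The first idea is to replace the analysis of dense regions by stationarity. Points with a sparse past cannot accumulate, so few of them are visited often afterwards. Likewise, a late return during which a new tree is found has a good chance of being the last one. Last returns after time $n$ have frequency $O(1/n)$. Only retracing is left.

The second idea controls retracing. Two strands at distance $w$ stay together for about $r/w$ collisions. On a beam $B$ of trajectories that are turned around, the return map is $z\mapsto b-z$, so $w=|b-2z|$. Hardy's inequality bounds $\int_B|b-2z|^{-1}dz$ by the perimeter of $B$, however complicated the beam is. Perimeters count trajectories that graze an edge, and stationarity controls those. The inequality fails for $d=2$, in agreement with [HC].

We obtain no rate for the tail of the retracing length. The central limit theorem therefore rests on a truncated variance that is monotone up to summable errors, together with an a priori diffusive upper bound.

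### 1.4. Organization of the paper

Section 2 sets up the exploration, and Section 3 states the induction hypothesis. Sections 4–6 carry out the induction. Sections 7–9 deduce Theorem 1.1.

We use the supremum norm, with balls $B(x,\rho)$ and $B_\rho=B(0,\rho)$. Straight pieces between collisions are *flights*. Up to Section 6, the constants $C,c$ depend only on $d$ and $(p_i)$. The symbol $o(1)$ refers to $r\to0$ with the other parameters fixed, uniformly in the induction time $N$.

## 2. Exploration process and preliminary estimates

### 2.1. Stationarity

The flow preserves Lebesgue measure. By the usual argument, the trajectory is almost surely defined for all $t\in\mathbb R$, and the configuration seen from the particle is stationary under $\mathbb P$. The law is invariant under time reversal and coordinate reflections.

Collisions occur at mean rate $\sum p_i=1$. Let $\mathbb P^{\rm c}$ be the Palm law of a collision at time $0$. By the Mecke formula [LP], it is obtained by adding a tree to $\omega$, starting on its boundary according to the flux measure, and conditioning on the starting point being uncovered.

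### 2.2. Fresh continuations and cuts

The *cell* of $x$ is $x+[-r/2,r/2]^d$. The *trace* of a path is the union of the cells of its points. We explore the trajectory forward and backward, deciding when to stop from what has been seen and from independent coins.

The trace $\Sigma$ of the revealed piece is a stopping set. Hence $\omega$ is conditionally Poisson outside $\Sigma$ [Z]. This also holds under $\mathbb P^{\rm c}$ and, by martingale convergence, when the whole past is revealed.

A *fresh path* is a translate of a trajectory with law $\mathbb P_u$. Consider an end of the revealed piece, with position $x$ and outward velocity $u$. Let $\omega'$ agree with $\omega$ outside $\Sigma$, be empty on the cell of $x$, and be an independent Poisson process on the rest of $\Sigma$. The trajectory $Y$ from $(x,u)$ in $\omega'$ is a fresh path, called the *fresh continuation*. The true trajectory follows $Y$ until $Y$ enters a revealed tree or hits a tree centred in $\Sigma$.

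Two consecutive paths are *compatible* if their traces meet only in the cell of the junction. A time $t$ is a *cut* of $X[a,b]$ if $X[a,t]$ and $X[t,b]$ are compatible. At an end that is not a collision, the true and fresh continuations coincide whenever either is compatible with the revealed piece. This gives the following.

> **Factorization.** On the event that given deterministic times are cuts, the law of $X$ equals that of a concatenation of independent fresh paths with matching velocities, restricted to the same event.

We also need a notion that tolerates crossings. A path $Y$ *interacts* with a union $S$ of polygonal paths if either of the following occurs:

- $Y$ has a collision before time $r^{1/3}$, or within distance $\sqrt r$ of $S$;
- after time $r^{1/3}$, it comes within $\sqrt r$ of a collision point of $S$, or of a flight of $S$ parallel to its current flight.

An end is *open for time $\ell$* if the straight outward path of duration $\ell$ enters no revealed tree and does not interact with the revealed piece. At an open end, the trajectory follows the fresh continuation as long as the latter does not interact with that piece.

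### 2.3. Preliminary estimates

In the *Markov flight*, the velocity components change sign independently, at rates $p_i$.

**Lemma 2.1.** *Fix a bounded time interval, a point $x$, and a line $\ell$ with direction in $\mathcal V$. For the Markov flight, the following events have probability tending to zero with $w$, uniformly in $x$ and $\ell$:*

(a) *the line of a flight other than the first passes within $w$ of $x$;*

(b) *a flight not parallel to $\ell$ ends with a collision within $w$ of $\ell$;*

(c) *a flight preceded by reversals in two different coordinates passes within $w$ of $\ell$.*

*Proof.* Condition on the velocities and on all flight durations but one. In (a), leave free the preceding duration. In (b), leave free that of the flight itself. In (c), the velocities so far span at least three dimensions. Leave free the duration of a flight whose direction is outside the span of $\ell$ and the current velocity. Each event confines the free duration to an interval of length $O(w)$. ∎

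The same argument shows that the Markov flight is almost surely simple. Indeed, while only one coordinate reverses, the others are monotone. The next lemma is the Boltzmann–Grad limit [G, LT].

**Lemma 2.2.** *On a fixed time interval, $X$ converges in total variation to the Markov flight as $r\to0$. The impact points become independent and uniform on their facets.*

*Proof.* Fix a simple path of duration $T$, with reversals in coordinates $i_j$ at times $t_j$. For small $r$, it is the trajectory as soon as a suitable tree sits at each corner and no other centre lies in its trace. The centres allowed for the $j$th tree have volume $p_{i_j}r^{d-1}dt_j$. The trace has volume $(T+o(1))r^{d-1}$. The Mecke formula gives the limiting density $e^{-T}\prod_jp_{i_j}$, and Scheffé's lemma concludes. ∎

Consequently, on a fixed interval and with probability $1-o(1)$, the path is in *general position*:

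- Non-consecutive flights are at distance at least $r^{1/4}$. So are the lines of distinct parallel flights.
- The first flight lasts at least $r^{1/4}$.
- Every line through $0$ with direction in $\mathcal V$ is at distance at least $r^{1/4}$ from all collision points and parallel flights. The only exceptions are the first flight and its endpoint, on their own line.

Let $\mu_S(A)$ be the time spent by $S$ in $A$ plus its number of collisions there. We call $S$ *$(J,a)$-sparse at $x$* if $\mu_S(B(x,\rho))\le J\rho^a$ for all $\rho\ge1$.

**Lemma 2.3.** *Let $a\le5$, $M\le\infty$ and $\rho_0\ge1$. The probability that $X[-M,0]$ is $(J,a)$-sparse at $0$, while $\mu_{X[0,M]}(B_\rho)>\lambda\rho^{a+1}$ for some $\rho\ge\rho_0$, is at most $CJ/(\lambda\rho_0)$. The same holds with past and future exchanged.*

*Proof.* Let $A$ be the set of $s$ such that $X[s-M,s]$ is $(J,a)$-sparse at $X_s$. By stationarity,
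$$\mathbb E\big[1_{0\in A}\,\mu_{X[0,M]}(B_\rho)\big]=\mathbb E\int_0^1\mu(dt)\int_{t-M}^t1_{s\in A}1_{|X_s-X_t|\le\rho}\,ds,$$
where $\mu(dt)$ counts time and collisions. Apply sparsity at times $s$ approaching the last one that contributes. The inner integral is then at most $J(2\rho)^a$. Use Markov's inequality and sum over dyadic $\rho$. ∎

An *edge* is an intersection of two non-parallel facets, of one tree or of two. A tree is *isolated* if no other centre is within $20r$ of its centre. Its *neighbourhood* is the ball of radius $10r$ around its centre. Let $\mathbb P^y$ be the law with an isolated tree centred at $y$, and Poisson elsewhere.

**Lemma 2.4.** *For $0<w\le2r$ and every event $A$,*
$$\mathbb P(A,\ 0\text{ is within }w\text{ of an edge})\le C\frac{w^2}{r}\Big(r+\sup_{r/2<|y|\le3r}\mathbb P^y(A)\Big).$$

*Proof.* The centres of trees with an edge within $w$ of $0$ have volume at most $Cw^2r^{d-2}$. Pairs of centres producing such an edge have volume at most $C(wr^{d-1})^2$. An added tree is isolated with probability $1-O(r)$. Apply the Mecke formula. ∎

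Under $\mathbb P^y$, the trajectory crosses the neighbourhood with at most one collision. With error $o(1)$, each outward half is a fresh path until it comes back near that tree.

## 3. Induction hypothesis and structure of the proof

Fix a small $\varepsilon>0$.

**Assumption H($N$): many cut times.**
$$\mathbb P\big(0\text{ is not a cut of }X[-N,N]\big)\le\varepsilon.$$

**Theorem 3.1.** *For every sufficiently small $\varepsilon$ and all $r<r_0(\varepsilon)$, Assumption H($N$) holds for every $N\le\infty$.*

Lemma 2.2 gives H($N$) up to any prescribed constant, once $r$ is small. In Sections 4–6 we assume H($N$) for a large $N$ and prove H($N+1$). The case $N=\infty$ follows by monotone convergence.

Choose $L=C\log(1/\varepsilon)$ so that the Markov flight reverses two different coordinates before time $L$, except with probability $\varepsilon^2$. From now on, *open* means open for time $L$. *Wide open* means open for time $2L$ with $2\sqrt r$ in place of $\sqrt r$. Fresh paths are run for time
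$$\bar N=N+N^{1/100}.$$
All further parameters are chosen after $\varepsilon$. The starting value of $N$ is chosen next, and $r$ last.

## 4. Anticoncentration and escape from a sparse past

### 4.1. Good blocks

We use the following inequality of Bobkov and Chistyakov [BC]. If $K$ independent random vectors in $\mathbb R^k$ have densities bounded by $A$, their sum has density bounded by $(e/K)^{k/2}A$.

Put $\kappa=10^{-5}$ and $\eta=2^{-d-3}$. The *scales* are the integers $n_0(2K)^j$, for large constants $n_0$ and $K$.

**Lemma 4.1.** *For each scale $n\le N$ there is a set of paths of duration $n$, called good blocks, with $\mathbb P_u$-probability at least $1-\eta$ for every $u$. Given goodness and the two end velocities, the displacement has density at most $Cn^{-(1/2-\kappa)d}$. Each of its coordinates has density at most $Cn^{-(1/2-\kappa)}$.*

*Proof.* The endpoint of the Markov flight has a density once every coordinate has reversed. Lemma 2.2 therefore gives the claim at a large scale $n_0$, after discarding paths where the densities are too large.

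Split a path at the next scale into $2K$ blocks. Keep it if all junctions are cuts and at least $K$ blocks are good. By factorization, this fails with probability at most $2K\varepsilon+e^{-cK}\le\eta/2$. Also discard final velocities whose remaining mass is below $2^{-d-1}\eta$. This costs at most $\eta/2$.

For the independent concatenation, condition on the junction velocities and on which blocks are good, and apply [BC]. For $k=d$ and $k=1$, the density bound is multiplied by at most
$$2^{d+1}\eta^{-1}(e/K)^{k/2}\le(2K)^{-(1/2-\kappa)k},$$
provided $K$ is large. ∎

**Lemma 4.2.** *There are $I_0=I_0(\varepsilon)$ and an event $G$ for the forward path, with $\mathbb P_u(G^c)\le C\varepsilon$, such that*
$$\mathbb P_u(G,\ |X_t-x|\le\rho)\le I_0\rho^dt^{-d/3}\qquad(1\le t\le\bar N,\ \rho\ge1).\tag{4.1}$$
*On $G$, the path $X[0,\bar N]$ is $(I_0,4)$-sparse at $0$ and stays outside $B_\rho$ after time $I_0\rho^4$.*

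*Proof.* By the maximal ergodic inequality, except with probability $10\varepsilon$, at least $90\%$ of the integers in every initial interval of $[0,N]$ are cuts of $X[0,N]$.

Take a scale $n$ with $n^{1.1}\le N$, and put $k=\lfloor n^{0.1}\rfloor$. Some residue class modulo $n$ then delimits at least $k/2$ blocks in $[0,kn]$ whose two ends are cuts. By factorization, the probability that such a family exists with no good member is at most $n2^k\eta^{k/2}$.

Hence, except with probability $11\varepsilon$, every such scale $n\ge n(\varepsilon)$ has a good block in $[0,n^{1.1}]$ with cut ends. Given $t\le N$, use the largest scale with $n^{1.1}\le t$ and sum over the position of the block. On this event, $X_t$ has density at most $Ct^{-0.4d}$. For $t>N$, use $|X_t-X_N|\le N^{1/100}$. This proves (4.1).

Summing (4.1) over dyadic $\rho$ and integers $t\ge C(\varepsilon)\rho^4$ gives the last assertion, at a further cost $\varepsilon$. The maximal inequality bounds the number of collisions in $[0,t]$ by $Ct/\varepsilon$ for all $t\ge1$, at the same cost. Sparsity follows after increasing $I_0$. ∎

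### 4.2. Escaping is easy from a sparse set

**Lemma 4.3.** *For every $J\ge1$ there is $t_1=t_1(J,\varepsilon)$ such that the following holds for small $r$. Let $S$ be a union of at most three polygonal paths with velocities in $\mathcal V$, and suppose it is $(J,30)$-sparse at $0$. Let $Y$ be a fresh path from $0$. On $G$, outside an event of probability $C\varepsilon^2$:*

(a) *$\operatorname{dist}(Y_t,S)>\max(J,t^{1/6})$ for $t\ge t_1$;*

(b) *$\operatorname{dist}(Y_t,S)>\sqrt r$ for $t\ge L$;*

(c) *if the initial ray of duration $L$ does not interact with $S$, then neither does $Y$.*

*Proof.* The part of $S$ relevant at time $t\ge J$ is covered by $CJt^{30}$ unit balls. By (4.1), assertion (a) fails on $G$ with probability at most $C(J,\varepsilon)\sum_{t\ge t_1}t^{30-d/6}$. Choose $t_1$ accordingly.

Before time $t_1$, only a bounded number of flights of $S$ matter. Assertions (b) and (c) now follow from Lemmas 2.1 and 2.2 and the choice of $L$. ∎

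**Lemma 4.4.** *For every $J\ge1$ there is $t_2$ such that the following holds for small $r$. Let $X[s,t]$ be a revealed piece that is $(J,30)$-sparse at $X_s$, with $|X_t-X_s|\le J$ and both ends open. Suppose the outward rays are non-parallel, or at distance more than $\sqrt r$.*

*With conditional probability at least $1-C\varepsilon$, neither continuation has a collision within $r$ of the revealed piece or of the other continuation, and*
$$\operatorname{dist}\big(X[s-\bar N,s-t_2],\,X[s,t+\bar N]\big)>J.$$

*Proof.* Apply Lemma 4.3 at the forward end, with $S$ the revealed piece together with the backward ray. If it succeeds, the backward end remains open. The enlarged piece is still sparse, with a larger constant, by Lemma 4.2. Apply Lemma 4.3 again at the backward end. ∎

## 5. Late returns are retracings

### 5.1. Hairpins

Set $I=I_0/\varepsilon^2$ and $J_0=CIL^5$. For a large constant $N_0$, let $\tau$ be the first time $t$ at which either $X[0,t]$ fails to be $(I,5)$-sparse at $0$, or $t\ge N_0$ and $X_t\in B_{3L}$.

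Choose $T_0$ so that the Markov flight visits $B_{3L+1}$ after time $T_0$ with probability at most $\varepsilon^2$. Since $N$ is large, the pigeonhole principle gives $M\in[N+1,\bar N-2]$ with
$$\mathbb P(M-T_0-1\le\tau\le M)\le\varepsilon^2.\tag{5.1}$$

A piece $X[s,t]$ with $0<t-s\le M$ is a *turn* if it begins and ends with collisions on the same facet, and its first and last flights have opposite velocities. Its *beam* is the set of points of that facet which, with the same initial velocity, produce the same sequence of facets.

Up to a null set, a beam is a finite union of polytopes. Unfolding shows that its pieces have the same duration, and that their mutual distance never exceeds that of their starting points. Each tangential coordinate is reflected an odd number of times. Hence the map from starting point to endpoint has the form
$$z\longmapsto b-z.\tag{5.2}$$

**Definition 5.1.** A turn is a *hairpin* if its beam contains a turn with the following properties: it is $(J_0,5)$-sparse at its starting point, it has no intermediate collision within $2r^{1/3}$ of that point, and its backward end is wide open.

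Being a hairpin depends only on the beam. Every hairpin is $(CJ_0,5)$-sparse and has both ends open for time $2L$. It hits its end tree only at its two ends.

We say that the forward path *retraces* if the following hold:

- $X[0,N_0]$ is in general position, and its first collision occurs before time $L$;
- from time $\tau\le M$ on, the path runs backward along its initial part, within distance $r$ and hitting the same facets, until it is within $r$ of the origin;
- the piece between its two collisions with the first tree is a hairpin.

Let $q$ be the probability of retracing.

### 5.2. Other returns are unlikely

**Proposition 5.2.** $\mathbb P(\tau\le M\text{ and the path does not retrace})\le C\varepsilon^2$.

*Proof.* Put $D=T_0+2$. We can choose $T_1$ and $c_1>0$, independently of $N_0$, so that $X[0,N_0]$ has the following properties except with probability $C\varepsilon^2$:

- It is in general position, with a collision before time $L$.
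- It avoids $B_{3L+1}$ after time $T_0$, and $B_{D+1}$ after time $T_1$.
- Its collision points before $T_1$ are at distance at least $c_1$ from each other, from $0$, and from $\partial B_{3L}\cup\partial B_{D-1}$.
- These points are at distance at least $c_1r$ from the edges of their own trees.

We work on this event. The backward end at the origin is then open up to time $\tau$.

*Step 1: sparsity does not fail.* Reveal $X[0,\tau\wedge M]$. By Lemma 4.3, the past follows a fresh path in $G$ with conditional probability at least $1/2$. Lemma 2.3 therefore bounds the probability that sparsity fails at $\tau\le M$ by $CI_0/I=C\varepsilon^2$.

*Step 2: no new tree is found near the origin.* Let $\zeta\in[N_0,\tau\wedge M]$ be the first collision with a new tree centred in $B_D$, if there is one.

Call a position on a flight *obstructed* if some ray from it of duration $L$, with direction in $\mathcal V$ and not parallel to that flight, passes within $2\sqrt r$ of an earlier collision point or of an earlier flight parallel to the ray. Count the backward ray at the origin as an earlier flight.

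By sparsity, boundedly many flights are involved. Each pair contributes $O(\sqrt r)$ obstructed time. New trees are found at rate at most $1$, so $\zeta$ is obstructed with probability $o(1)$.

Otherwise Lemma 4.4 applies at time $\zeta$. With conditional probability at least $1/2$, it produces the event
$$E=\big\{|X_t|\le D+1\text{ for some }t\in[N_0,M]\big\}\cap\big\{\operatorname{dist}(X[-M,-t_2],X[0,M])>D+1\big\}.$$
This event cannot hold both at time $0$ and at a time $s\in[t_2,N_0]$. The first condition at $0$ would contradict the second at $s$. Stationarity gives $\mathbb P(E)\le t_2/N_0$, and so
$$\mathbb P(\zeta\text{ exists})\le2t_2/N_0+o(1).$$

*Step 3: little new volume is explored.* Consider the volume newly added to the trace inside $B_D$ between $N_0$ and $\zeta\wedge\tau\wedge M$. Its expectation, multiplied by $r^{1-d}$, is the probability just bounded.

Fix a small $\delta>0$, depending on $\varepsilon,T_0,c_1$, and then take $N_0$ large. Except with probability $C\varepsilon^2$, there is no $\zeta$ and the new volume is at most $\delta r^{d-1}$.

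*Step 4: the remaining returns retrace.* Suppose that $\tau\le M$ in the remaining case. Consider the last passage from $\partial B_{D-1}$ to $X_\tau$. It hits only trees of $X[0,T_1]$, and its flights have length at least $c_1/2$.

A transversal flight covers only $O(r^d)$ of the trace of such a flight. By Step 3, each flight of the passage therefore runs along a flight of $X[0,T_1]$, at distance at most $C\delta r/c_1$. General position forces the passage to follow $X[0,T_1]$, either forward or backward. It ends next to $X[0,T_0]$, which lies in $B_{D-2}$, so it runs backward.

For small $\delta$, it continues along the same facets to the origin unless it finds a new tree. That has conditional probability at most $C\delta T_0/c_1\le\varepsilon^2$. By (5.1), we may assume it arrives before time $M$.

The resulting turn is $(J_0,5)$-sparse. Inside $B_{3L}$, it consists only of the initial path and its reversed copy. General position makes it a hairpin. ∎

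**Lemma 5.3.** *Start two independent fresh paths within $Cr$ of each other, with velocities that are opposite in all coordinates but at most one. Stop each at its own time $\tau\wedge M$. Except with probability $C\varepsilon^2$, they come within $\sqrt r$ of each other only on their first flights, away from the collisions.*

*Proof.* Both paths fail to be in $G$ with probability at most $C\varepsilon^2$. Condition on one stopped path and apply Lemma 4.3(b) to the other. Then exchange their roles. Up to probability $C\varepsilon^2$, any close approach occurs in $B_{2L}$, hence between the parts before time $N_0$. Lemmas 2.1 and 2.2 conclude. ∎

Applying this lemma to the past and future of time $0$ gives
$$\mathbb P(0\text{ is not a cut of }X[-M,M])\le C\varepsilon^2+2q.\tag{5.3}$$

## 6. Hardy's inequality and the induction step

A turn $X[s',t']$ *extends* $X[s,t]$ if $s'<s$, $t'>t$, and the facets hit during $[s',s)$, read backward, are those hit during $(t,t']$. A hairpin is *minimal* if it extends no other hairpin. This again depends only on its beam.

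A piece is *final* if every hairpin whose time interval meets it is contained in it or extends it. Distinct hairpins that are both minimal and final have disjoint time intervals.

### 6.1. Strands that separate rarely meet again

**Lemma 6.1.** *Let $S=X[s,t]$ be a revealed piece that is $(CJ_0,5)$-sparse at $X_s$, with $|X_s-X_t|\le Cr$ and both ends open for time $2L$. Suppose the outward velocities are either non-parallel, or equal with outward lines at distance $w\le r$. Then $S$ is final with conditional probability at least $1-CL\varepsilon$.*

*Proof.* The two ends of a hairpin are collisions with the same tree. So the non-parallel case follows from Lemma 4.4.

In the other case, let $Y$ be the fresh continuation at one end, in the configuration $\omega'$. Let $Y'$ be the trajectory in $\omega'$ from the other end. While they hit the same facets, they stay within distance $w$, after a time shift. Interpolating between their starting points shows that they can separate only when $Y$ is within $w$ of an edge.

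*Step 1: separation in $\omega'$.* Call a time $a$ *clean* if:

- $Y[0,a]$ is $(I_0,4)$-sparse at $Y_a$;
- $Y_a$ is at distance at least $2r^{1/3}$ from earlier collision points, and at least $\sqrt r$ from earlier flights other than the current one;
- the rays from $Y_a$ with velocities in $\mathcal V$ are wide open, except the one pointing backward.

Apply Lemma 4.2 and general position to the reversed path. Each $a\le\bar N$ is then clean with probability at least $1-C\varepsilon$.

The cross-sections of the two traces have symmetric difference at least $cwr^{d-2}$. So the strands separate at rate at least $cw/r$ at clean times. Put $m=\min(M+1,CLr/w)$. Half of $[0,m]$ is clean, except with probability $C\varepsilon$. If $m<M+1$, separation therefore occurs before $m$ with probability at least $1-C\varepsilon$.

Call an approach to an edge *regular* if the tree is isolated and $Y$ entered its neighbourhood at a clean time. Under $\mathbb P^y$, that entrance time is clean with probability at least $1-C\varepsilon$. An irregular approach within $w$ lasts a time at least $w$ within distance $2w$. By Lemma 2.4 and stationarity, one occurs before $m$ with probability at most
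$$C(m+1)\frac wr\,\varepsilon\le CL\varepsilon.$$

*Step 2: the old piece does not interfere.* By Lemma 4.3, with probability at least $1-C\varepsilon$, the path $Y$ does not interact with $S$ and satisfies $\operatorname{dist}(Y_a,S)>\max(3L,a^{1/6})$ for $a\ge t_1$.

For $a\le t_1$, we also require the second cleanness condition relative to $S$, and openness relative to $S$ of the rays that can result from a separation. These fail only on a set of times of expected measure $o(1)$:

- For non-parallel rays and flights, this is the count of obstructed times in Proposition 5.2.
- For the straight ray and parallel flights, use Lemma 2.1(a).
- On the first flight, use the hypothesis instead. We may assume that this flight lasts less than $L$.

A new tree is met at such a time with probability $o(1)$.

Outside these exceptional events, the true continuations follow $Y$ and $Y'$. If they separate, they do so at a new isolated tree, and leave it along open, non-parallel rays. The revealed piece is then $(J,30)$-sparse there, for a fixed $J$. Indeed, for a separation time $a\ge t_1$, the old piece contributes only at radii $\rho\ge a^{1/6}$, where $(a+\rho)^5\le C\rho^{30}$. Apply Lemma 4.4, at a further cost $C\varepsilon$.

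*Step 3: finality.* Consider a hairpin that meets $S$ without being contained in it. Its ends must now be the $i$th and $j$th collisions of the common sequence, one on each strand. If $i\ne j$, it would hit its end tree at an intermediate time. Hence $i=j$, and it extends $S$. ∎

### 6.2. Edges rarely belong to minimal hairpins

**Lemma 6.2.** *Uniformly in $y$,*
$$\mathbb P^y(\text{time }0\text{ belongs to a minimal hairpin})\le C\varepsilon^2+CL\varepsilon q.$$

*Proof.* Apply Proposition 5.2 and Lemma 5.3 to the two outward halves. If neither retraces, then up to probability $C\varepsilon^2$ they hit no common tree and do not return to the tree at $y$ within time $M$. No hairpin contains time $0$.

Suppose the forward half retraces, which has probability at most $q+o(1)$. The other case is symmetric. Let $H$ be the resulting hairpin. Reveal the forward half until it has passed the tree at $y$ again, and reveal the backward half only inside the neighbourhood.

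By general position, up to probability $o(1)$, this piece satisfies the hypotheses of Lemma 6.1. Its outward velocities are equal exactly when the two passages hit the same facet or both miss the tree. If the piece is final, every hairpin containing time $0$ extends $H$, and so is not minimal. ∎

### 6.3. Proof of Theorem 3.1

Let $Q$ be the $\mathbb P^{\rm c}$-expected number of hairpins starting at time $0$. Stationarity gives $q\le LQ$.

Consider a hairpin whose endpoints are at distance $\Delta$. Its ends are open. With conditional probability at least $c\Delta/r$, the next tree met by one strand is missed by the other, and then it has no extension. The distance between the strands is preserved under extension. So the expected number of hairpins extending it is at most $Cr/\Delta$.

Every hairpin is minimal or extends a minimal one. By stationarity,
$$Q\le C\,\mathbb E^{\rm c}\sum_{\text{minimal hairpins from }0}\frac r\Delta.\tag{6.1}$$

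On a beam $B$ we have $\Delta=|b-2z|$, by (5.2). In $\mathbb R^{d-1}$, the Euclidean unit radial field centred at $b/2$ has divergence $(d-2)/\|z-b/2\|_2$. The divergence theorem gives Hardy's inequality
$$\int_B\frac{dz}{\|z-b/2\|_2}\le\frac{\operatorname{Per}(B)}{d-2}\le C\liminf_{w\to0}\frac{\operatorname{Leb}\{z\in B:\operatorname{dist}(z,B^c)<w\}}{w}.$$

A trajectory starting on $\partial B$ meets an edge. A hairpin starting within $w$ of $\partial B$ therefore passes within $w$ of an edge. Let $R(w)$ be the rate of minimal hairpins of duration at least $w$ that do so. Under $\mathbb P^{\rm c}$, the starting point is uniform on the uncovered part of its facet. Thus (6.1) and Fatou's lemma give
$$Q\le Cr\liminf_{w\to0}R(w)/w.$$

Each hairpin counted by $R(w)$ is final with conditional probability at least $1/2$, by Lemma 6.1. The final ones are disjoint, and each spends time at least $cw$ within $2w$ of an edge. Lemmas 2.4 and 6.2 give
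$$cwR(w)\le C\frac{w^2}r\big(\varepsilon^2+L\varepsilon q\big).$$
It follows that $q\le CL\varepsilon^2+CL^2\varepsilon q$.

Since $L=C\log(1/\varepsilon)$, this yields $q\le CL\varepsilon^2$ for small $\varepsilon$. The right side of (5.3) is then at most $\varepsilon$. As $M\ge N+1$, we have proved H($N+1$). ∎

From now on $\varepsilon$ and $r$ are fixed, and constants may depend on them. We use Section 4 with $N=\infty$.

## 7. A diffusive upper bound

We use the following property of cubes. When $X^i$ reaches a new maximum, no revealed tree has its lower facet above that level. So $X^i$ keeps increasing until a new tree is found.

**Proposition 7.1.** *For $T\ge1$, we have $\mathbb E\max_{t\le T}|X_t|\le C\sqrt T$.*

*Proof.* Let $\phi(h)$ be the mean flux per unit area of trajectories that leave $\{x_i=0\}$ upward and reach level $h$ before returning.

Let $\omega_h=\omega\cap\{y_i\le h+r/2\}$. These trajectories depend only on $\omega_h$, and in $\omega_h$ they continue up to level $h+r$. Let $\mathcal T_u$ be the stationary set of points where they arrive with velocity $u$. Flux conservation and symmetry show that its density is $c\phi(h)$.

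We join two such trajectories by a corner reflector. Take a point $a$ at a height in $[h+1,h+2]$. For each coordinate $j$, place a tree whose facet facing the velocity $u$ lies in $\{x_j=a_j\}$. Put its centre within $r/4$ of $a$ in the other coordinates. A ray with velocity $u$ passing within $cr$ of $a$ hits each of these facets once. It leaves along its image under the point reflection about $a$.

Suppose the ray starts at $x\in\mathcal T_u$ and comes back at another point of $\mathcal T_u$. Suppose also that it meets no other tree of $\omega\setminus\omega_h$; this concerns only a bounded stretch of time. By time reversal, it then returns to level $0$.

By the Mecke formula, this event has conditional probability at least $c\operatorname{Leb}(\mathcal T_u\cap B(x,cr))$ given $\omega_h$. Integrate over $x\in\mathcal T_u$, partition the hyperplane into small cubes, and apply Cauchy–Schwarz. We obtain
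$$\phi(h)-\phi(h+3)\ge c\phi(h)^2,\qquad\text{and hence}\qquad\phi(h)\le C/h.$$

Trajectories entering the slab $\{0<x_i<h\}$ sweep disjoint parts of phase space until they leave it. Those that stay for time $t$ therefore have flux at most $Ch/t$. Taking $h=\sqrt t$ gives
$$\mathbb P(X^i_s>0\text{ for all }0<s\le t)\le C/\sqrt t.$$
By stationarity and symmetry, this is the probability that $X^i$ is at a new maximum at time $t$. Integrate over $t\le T$. ∎

## 8. Relaxed times and concatenation

A past is *free* if its fresh continuation over time $L$ is compatible with it with probability at least $1-\sqrt\varepsilon$. An integer time is *$\rho$-relaxed* if its past is free and satisfies the $(I,5)$-sparsity bound at the current position for radii up to $\rho$. It is *relaxed* if this holds for every $\rho$. These properties are inherited by shorter pasts.

By Lemma 4.3, the fresh continuation at a relaxed time is compatible forever with probability at least $1-2\sqrt\varepsilon$. A *tick* is a relaxed time that is a cut of the whole trajectory. Theorem 3.1 and Lemma 4.2 show that $0$ is a tick with probability at least $1-2\sqrt\varepsilon$.

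Let $\mathcal E$ be the event that there is a tick, and let $\mathbb P^0=\mathbb P(\,\cdot\mid0\text{ is a tick})$. Under $\mathbb P^0$, list the ticks as $(\theta_k)_{k\in\mathbb Z}$ with $\theta_0=0$, and put $W_k=X_{\theta_k}$. The increments of $W$ are stationary, and those before $0$ are determined by the past. Kac's lemma gives
$$\mathbb E^0\theta_k\le2k.\tag{8.1}$$

**Lemma 8.1.** (a) *Time $0$ is $\rho$-relaxed but not relaxed with probability at most $C/\rho$.*

(b) *For every scale $n$ there is an event $G_n$ for the past, with $\mathbb P(0\text{ is relaxed},G_n^c)\le C/n$, such that*
$$\mathbb P(G_n,\ |X_{-t}-x|\le\rho)\le C\rho^dt^{-d/8}\qquad(t\ge n^3).$$

*Proof.* For (a), reveal the past until sparsity first fails. If this piece is free, the future follows a path in $G$ with conditional probability at least $1/2$. Apply Lemma 2.3 in reversed time.

For (b), start a trial at a relaxed time. It succeeds if the next block of duration $n$ is good and both its ends are cuts. This has conditional probability at least $1/2$.

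A failure is detected at the end of the block, or later when one of its ends ceases to be a cut. In the second case, no time strictly between the block and the detection is a cut. Restart at the next relaxed time. A failed trial thus uses at most $n+2$ ticks, and a success occurs within $n^2$ ticks except with probability $Ce^{-cn}$.

Apply this from the tick $\theta_{-2n^2}$ and use (8.1). With $\mathbb P^0$-probability at least $1-C/n$, the interval $[-n^3,0]$ contains a good block whose ends are cuts of the past. Let $G_n$ require this at every scale at least $n$. A relaxed time is a tick with conditional probability at least $1/2$, which gives the first bound. The second follows by factorization, as in Lemma 4.2. ∎

**Proposition 8.2.** *Put $\gamma=10^{-3}$ and $\chi_k(\lambda)=\mathbb E^0e^{i\lambda\cdot W_k}$. Then*
$$\mathbb E^0\Big|\mathbb E^0\big[e^{i\lambda\cdot W_k}\mid X(-\infty,0]\big]-\chi_k(\lambda)\Big|\le Ck^{-\gamma}\big(1+|\lambda|\sqrt k\big).\tag{8.2}$$
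*Moreover, the increments of $X$ are ergodic under $\mathbb P(\,\cdot\mid\mathcal E)$.*

*Proof.* Take a scale $n\asymp k^{1/10}$, and put $m=n^3$ and $\rho=n^{1/6}$. At first we condition only on $0$ being relaxed.

*Step 1: a continuation with a fixed law.* Let $U$ be the set of good blocks of duration $n$ that are compatible with an independent fresh past, and with an independent fresh future, each with probability at least $1-\sqrt\varepsilon$. Then $\mathbb P(U)\ge3/4$.

A trial at a relaxed time uses two successive fresh blocks of duration $n$, followed by a fresh tail. For $\beta\in U$, let $a(\beta)$ be the conditional probability that the first block is good, is compatible with the past, ends with the initial velocity of $\beta$, and is compatible with $\beta$.

Each final velocity has probability at least $2^{-d}-2\varepsilon$. To see this, apply Lemma 2.2 at a fixed large time, factorize there, and use stationarity. Hence
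$$a(\beta)\ge2^{-d}-2\varepsilon-\eta-3\sqrt\varepsilon\ge2^{-d-1}.$$

If the second block is $\beta\in U$ and these conditions hold, accept it with probability $2^{-d-1}/a(\beta)$. The accepted second block has the sub-probability law $\frac12\mathbb P(\,\cdot\cap U)$, whatever the past.

The trial *succeeds* if, in addition, the tail is compatible with the second block forever. This has probability at least $1/4$. Given success, the path $Z$ formed by the second block and the tail has a fixed law.

A failed trial ends after its two blocks, or when its tail becomes incompatible with the second block. It uses at most $2n+2$ ticks. We run successive trials that start before time $m$.

*Step 2: the trials describe the true trajectory.* Declare an error, and stop, in either of the following cases, if it occurs before the trial has failed:

- after a good first block, the second block comes within $\rho$ of the path preceding the trial;
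- after acceptance, the tail comes within $\rho$ of the path preceding the second block.

In the first case, the relevant part of the past has length at most $Cn^5$. Lemma 4.1 bounds the total probability by $Cmn^6\rho^dn^{-0.49d}$.

In the second case, stop the tail if its $\mu$-mass within some distance $R\ge m$ of its start exceeds $(3R)^6$. Before an error or a failure, the tail is the true path. Lemma 2.3 shows that this stopping occurs with probability at most $C/m$.

For errors involving times after $-m^{16}$, use the density of the displacement of the second block. For earlier times, use Lemma 8.1(b); the tail starts in $B_{2m}$, and its shape is independent of the past given its initial velocity. On $G_n$, the total probability is at most
$$Cm\,(m^{16})^7\rho^dn^{-0.49d}+Cm\sum_{t\ge m^{16}}t^6m^dt^{-d/8}.$$
For $d\ge2000$, all errors together have probability at most $C/n$.

Let $\mathcal C$ be the event that a trial starting at some time $\sigma\le m$ succeeds, with no error in earlier trials, and that $0$ is a cut of $X(-\infty,\sigma]$. Given $\mathcal C$, the path $Z$ is independent of the past.

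If $0$ is a tick, (8.1) gives at least $n^2$ ticks before time $m$, except with probability $C/n$. Hence $\mathcal C$ and $\{0\text{ is a tick}\}$ differ by probability at most $C/n$. Up to that error, the future under $\mathbb P^0$ follows, from a time at most $2m$, a path $Z$ independent of the past.

*Step 3: comparison of clocks.* Define the ticks of $Z$ using $Z$ alone. On the tail, every true tick is a tick of $Z$. Every tick of $Z$ there is a true cut and is truly $\rho$-relaxed.

By (8.1) and Lemma 8.1(a), the two counts differ by at most $k\rho^{-1/2}$ up to time $\theta_{2k}$, except with probability $C\rho^{-1/4}$. The ticks with indices within $k\rho^{-1/2}$ of $k$ span a time at most $k\rho^{-1/4}$, with the same error.

By Proposition 7.1, the displacement over this span is at most $\sqrt k\,\rho^{-1/16}$, except with probability $C\rho^{-1/16}$. Since $\rho\asymp k^{1/60}$, the variable $W_k$ is within $Ck^{1/2-\gamma}$ of a function of $Z$, except with probability $Ck^{-\gamma}$. This proves (8.2).

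*Step 4: ergodicity.* The ergodic average of a bounded local function of the increments is determined by the past. Up to probability $C/n$, it is also determined by $Z$. Letting $n\to\infty$ shows that it is constant under $\mathbb P^0$, and hence on $\mathcal E$.

This gives ergodicity for integer shifts. Since $\mathbb P(\mathcal E)>1/2$, the event $\mathcal E$ is also invariant under real shifts, up to null sets. ∎

## 9. Completion of the proof of Theorem 1.1

Paths in $G$ are transient. By ergodicity, $X$ is almost surely transient on $\mathcal E$. Also $\mathbb P(\mathcal E)\ge1-2\sqrt\varepsilon$, and $\varepsilon$ can be taken to zero with $r$.

### 9.1. Effective diffusion

By (8.1) and Proposition 7.1, the variables $W_k/\sqrt k$ are tight. Their laws are symmetric in each coordinate. Iterating (8.2) gives
$$|\chi_{jk}(\lambda)-\chi_k(\lambda)^j|\le Cjk^{-\gamma}\big(1+|\lambda|\sqrt k\big).\tag{9.1}$$

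Take $j=\lfloor c/(k|\lambda|^2+k^{-\gamma/2})\rfloor$ with $c$ small. If $j\ge1$, tightness and (9.1) give $\chi_k(\lambda)>0$ and $\chi_k(\lambda)^j\ge1/2$. In all cases,
$$1-\chi_k(\lambda)\le C\big(k|\lambda|^2+k^{-\gamma/2}\big).\tag{9.2}$$

Fix a coordinate $i$. With $g$ a standard Gaussian variable, define for $s>0$
$$F(k,s)=\frac{\mathbb E^0\big[1-e^{-s^2(W_k^i)^2/2}\big]}{ks^2}=\frac{\mathbb E_g\big[1-\chi_k(sge_i)\big]}{ks^2}.$$
This function is non-increasing in $s$. Put $s_k=k^{-1/2-\gamma/8}$. For $s\asymp s_k$, equations (9.1) and (9.2) give
$$F(k,s)\le C,\qquad|F(2k,s)-F(k,s)|\le Ck^{-\gamma/4}.\tag{9.3}$$

In particular, $F(2k,s_{2k})\ge F(k,s_k)-Ck^{-\gamma/4}$. So $F(k,s_k)$ converges along any doubling sequence, to a finite limit $D_i/2$. Monotonicity and (9.3) show that $F(k,as_k)$ has the same limit for every $a>0$.

Let $\nu_k$ be the law of $s_kW_k^i$, divided by $ks_k^2$. Along the doubling sequence,
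$$\int(1-e^{-x^2/2})^2\,\nu_k(dx)=2F(k,s_k)-2F(k,\sqrt2s_k)\longrightarrow0.$$
Hence $\nu_k(|x|>a)\to0$ and $\int_{|x|\le a}x^2\nu_k(dx)\to D_i$ for every $a>0$. Use this for all coordinates, together with reflection symmetry. Locally uniformly in $\lambda$, we get
$$\frac{1-\chi_k(s_k\lambda)}{ks_k^2}\longrightarrow\frac12\sum_iD_i\lambda_i^2.$$

Given a large $T$, choose $k$ in the sequence with $s_k\asymp T^{-1/2}$. Divide the ticks into groups of size $k$. There are $O(k^{\gamma/4})$ groups on the time scale $T$, so the errors in (8.2) sum to $o(1)$.

The finite-dimensional distributions of $T^{-1/2}W_{\lfloor Tt\rfloor}$ therefore converge to those of Brownian motion with covariance $\operatorname{diag}(D_i)$. The convergence also holds conditionally on the past, in probability. In particular, $D_i$ does not depend on the doubling sequence.

To show that $D_i>0$, take a large scale $n$ and an integer $t\in[n,2n]$. Use Lemma 4.1 and factorization at time $n$. With probability at least $1/2$, both $0$ and $t$ are ticks and $|X^i_t|\ge n^{1/2-2\kappa}$. Summing over $t$ gives some $k\in[n/4,2n]$ with
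$$\mathbb P^0\big(|W^i_k|\ge n^{1/2-2\kappa}\big)\ge1/8.$$
Start the doubling sequence at this $k$. Then $D_i/2\ge ck^{-4\kappa}-Ck^{-\gamma/4}$, which is positive for large $k$.

Under $\mathbb P(\,\cdot\mid\mathcal E)$, consider the process seen from the first tick after $0$. Its density with respect to $\mathbb P^0$ is proportional to $-\theta_{-1}$, a function of the past. So it has the same limit.

By ergodicity, ticks have a deterministic density $\vartheta>0$ on $\mathcal E$. By Proposition 7.1, a time error $o(T)$ around a deterministic time moves the particle by $o(\sqrt T)$ in probability. This proves convergence of the finite-dimensional distributions in Theorem 1.1(1), with $\sigma_i^2=\vartheta D_i$.

### 9.2. Travelling far is unlikely

**Lemma 9.1.** *Fix $\alpha>0$ and a coordinate $i$. For large $T$, the forward exploration has a stopping time $\zeta$ with the following properties. On $\{\zeta<\infty\}$, we have $X^i_\zeta\ge\alpha\sqrt T/2$, and the trajectory follows its fresh continuation forever with conditional probability at least $0.9$. The probability that $X^i$ reaches $\alpha\sqrt T$ before time $\zeta\wedge T$ tends to zero.*

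*Proof.* Put $h=T^{1/25}$, and measure height by $X^i$. Let $\mathcal L_t$ be the event that:

- the path starts with an upward flight of duration at least $1$, and stays at or above $X^i_1$ during $[1,t]$;
- $X^i_t\ge h$, and the forward end at time $t$ is open;
- $X[0,t]$ satisfies the $(I_0,4)$-sparsity bound at $X_t$ for radii less than $h$.

By Lemma 4.2, general position and Section 9.1, the following has probability at least $1/4$: the past of $0$ is $(I_0,4)$-sparse, leaves the forward end open, and reaches height $-h$ within time $h^3$.

Reveal the past until it reaches that height. With conditional probability at least $e^{-3}$, it finds no new tree for three more units of time. It then keeps descending, and it flies straight after a time $Cr$. Reading this path forward and using stationarity gives
$$\int_0^{h^3+3}\mathbb P(\mathcal L_t)\,dt\ge c.$$
So for some $t\le h^3+3$ we have $\mathbb P_u(\mathcal L_t)\ge ch^{-3}$. By symmetry, this holds for every upward $u$.

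Now make an attempt at the first passage of each of a sequence of levels, spaced by $h^3+5$, between $\alpha\sqrt T/2$ and $\alpha\sqrt T$. An attempt asks for no new tree during one unit of time, followed by $\mathcal L_t$. Such a continuation is compatible with the revealed piece. There are at least $c\alpha\sqrt T h^{-3}$ attempts, so the probability that all are made and fail tends to zero.

Let $\zeta$ be the end of the first successful attempt, provided the total $\mu$-mass so far is at most $h^{30}=T^{6/5}$. Before time $T$, that condition fails with probability $O(T^{-1/5})$. At time $\zeta$, the revealed piece is $(I_0,30)$-sparse and its forward end is open. Lemma 4.3 concludes. ∎

Up to a null set, $\mathcal E$ is the event that the forward ergodic averages are those of $\mathbb P(\,\cdot\mid\mathcal E)$. This event is unaffected by any finite initial piece. Its conditional probability at $\zeta$ is therefore at least $1/2$ on $\{\zeta<\infty\}$.

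Since $\zeta\ge\alpha\sqrt T/2$, Lévy's zero–one law gives $\mathbb P(\mathcal E^c,\zeta<\infty)\to0$. Applying Lemma 9.1 to every coordinate and both signs proves Theorem 1.1(2).

Finally, take $\delta>0$ small in terms of $\alpha$. By Proposition 7.1, a fresh path stays within $\alpha\sqrt T/4$ of its start for time $\delta T$, with probability at least $0.9$. Lemma 9.1 and the convergence already proved give
$$\limsup_{T\to\infty}\mathbb P\Big(\max_{t\le\delta T}X^i_t\ge\alpha\sqrt T\Big)\le2\limsup_{T\to\infty}\mathbb P\Big(X^i_{\delta T}\ge\tfrac14\alpha\sqrt T\Big)\le Ce^{-c\alpha^2/\delta}.$$
The right side is $o(\delta)$. Together with stationarity of the increments, this proves tightness and completes the proof of Theorem 1.1. ∎

## References

[BC] S. G. Bobkov and G. P. Chistyakov, *Bounds on the maximum of the density for sums of independent random variables*, J. Math. Sci. 199 (2014).

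[BH] H. van Beijeren and E. H. Hauge, *Abnormal diffusion in Ehrenfest's wind-tree model*, Phys. Lett. A 39 (1972).

[CT] A. Collevecchio and P. Tarrès, *Transience and diffusion for once-reinforced random walk on periodic lattices*, arXiv:2612.32408.

[DCB] C. P. Dettmann, E. G. D. Cohen and H. van Beijeren, *Microscopic chaos from Brownian motion?*, Nature 401 (1999).

[DHL] V. Delecroix, P. Hubert and S. Lelièvre, *Diffusion for the periodic wind-tree model*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

[EE] P. Ehrenfest and T. Ehrenfest, *Begriffliche Grundlagen der statistischen Auffassung in der Mechanik*, Encykl. Math. Wiss. (1912).

[EGH] D. Elboim, A. Gloria and F. Hernández, *Diffusivity of the Lorentz mirror walk in high dimensions*, arXiv preprint (2025).

[EK] D. Elboim and G. Kozma, *Once-reinforced random walk in high dimensions*, arXiv:2601.17972.

[ES] D. Elboim and A. Sly, *Infinite cycles in the interchange process in five dimensions*, arXiv preprint (2022).

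[G] G. Gallavotti, *Divergences and the approach to equilibrium in the Lorentz and the wind-tree models*, Phys. Rev. 185 (1969).

[HC] E. H. Hauge and E. G. D. Cohen, *Normal and abnormal diffusion in Ehrenfest's wind-tree model*, J. Math. Phys. 10 (1969).

[LM] C. Lutsko and J. Marklof, *Loss of memory in the periodic Ehrenfest model with small polyhedral scatterers*, arXiv:2609.04371.

[LP] G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press (2017).

[LT] C. Lutsko and B. Tóth, *Invariance principle for the random wind-tree process*, Ann. Henri Poincaré 22 (2021), arXiv:1912.02492.

[Z] S. Zuyev, *Stopping sets: gamma-type results and hitting properties*, Adv. Appl. Probab. 31 (1999).
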